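# A short proof of uniformity for quadratic points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Ge's uniform bound for quadratic points on curves. We also prove, in every dimension, the uniform Mordell–Lang theorem for families on which that bound rests. The main inputs are three classical inequalities, due to Vojta–Rémond, Siu and Zhang. The main new step is a local calculation that replaces the Ax–Schanuel theorem.

## 1. Introduction

Varieties are reduced, separated and of finite type over $\overline{\mathbb Q}\subset\mathbb C$. Points are $\overline{\mathbb Q}$-points, except in analytic arguments. For a closed subvariety $X$ of an abelian variety, let $X^\circ$ be the set obtained by removing from $X$ all translates of positive-dimensional abelian subvarieties that it contains.

**Theorem 1.** *Let $\mathcal A\to S$ be an abelian scheme over a variety, and let $\mathcal X\subset\mathcal A$ be a closed subvariety, with fibres $X_s\subset A_s$. There is a constant $c$ such that, for every $s\in S$ and every subgroup $\Gamma\subset A_s(\overline{\mathbb Q})$ of finite rank $r$,*
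$$\#(X_s^\circ\cap\Gamma)\le c^{1+r}.$$

**Theorem 2.** *For each $g\ge3$ there is a constant $c(g)$ with the following property. Let $C$ be a smooth, projective, geometrically irreducible curve of genus $g$ over a number field $F$, neither hyperelliptic nor bielliptic over $\overline{\mathbb Q}$. Let $\rho$ be the rank of $\operatorname{Jac}(C)(F)$. Then $C$ has at most $c(g)^{1+\rho}$ points of degree at most $2$ over $F$.*

### Previous results

Harris and Silverman [HS] deduced finiteness in Theorem 2 from Faltings's theorem [F]. Rémond [R2] obtained a bound as in Theorem 1 that also depends on the height of $A_s$. For curves in their Jacobians, this dependence was removed by Dimitrov–Gao–Habegger [DGH] and Kühne [K]. Yuan [Y1] gave another proof of that case, and Yu–Yuan–Zhou [YYZ] made it explicit.

Ge [Ge, Theorem 1.1] proved Theorem 2 with a constant that also depends on $[F:\mathbb Q]$. He deduced it from his main theorem [Ge, Theorem 1.2]. That is the case of Theorem 1 where the $X_s=X_s^\circ$ are integral surfaces generating $A_s$, the moduli map is quasi-finite, and $A_s$ has large height. His Theorem 1.3 is the case of curves with $X_s=X_s^\circ$. Thus Theorems 1 and 2 contain all three of his theorems.

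Gao, Ge and Kühne [GGK] proved the uniform Mordell–Lang conjecture, which implies Theorems 1 and 2. Both [Ge] and [GGK] use:

- Gao's non-degeneracy theorem [Ga], which rests on the mixed Ax–Schanuel theorem;
- the height inequality of [DGH];
- Kühne's equidistribution theorem in families;
- Rémond's versions of the Vojta and Mumford inequalities, and his lemma for eliminating the height of $X$.

Two further approaches appeared in 2026. Han, Luo and Yu [HLY] treat semiabelian varieties, using the geometric Zilber–Pink theorem, adelic line bundles on quasi-projective varieties, and equidistribution. Lin, Lu and Yap [LLY] obtain a uniform height gap by proving the Bogomolov conjecture over globally valued fields, using Arakelov theory on adelic curves.

### What is new

The statements are known, and the contribution is the proof. From the list above we use only Vojta's inequality. Some input of that strength is unavoidable, since Theorem 1 contains the Mordell conjecture. The rest is handled as follows.

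1. Non-degeneracy follows from separating $w$ and $\bar w$ in one tangency condition (Lemma 3). No functional transcendence, o-minimality or monodromy is needed.
2. One construction, the graph of multiplication by $N$, gives both the height inequality and the uniform Bogomolov bound (Proposition 5). Estimates up to constant factors suffice, so we need no limit measure and no equidistribution theorem.
3. A linear section of the Hilbert scheme lets us apply this gap to the family of all $X_s-x$ with $x\in X_s$. The resulting inequality (8) separates large and small points alike.

Several ideas are borrowed, and are proved here in the form needed. The use of Hilbert schemes is from [Ge]. The link between Betti maps and derivatives of periods is studied in [ACZ]. The use of Siu's inequality is from [Ha, DGH]. Perturbing a metric and comparing two volume forms near a diagonal is the method of [SUZ, U, Z2], carried to families in [K]. Replacing Mumford's inequality by a stronger gap principle is due to Yuan [Y1, Y2] for curves and to [HLY] in general. The induction in Step 3 of §5 goes back to [CHM] and is used in [Ge].

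## 2. Standard tools

On projective space, $h\ge0$ is the absolute logarithmic Weil height with $\ell^2$-norms at the archimedean places. The form $\theta$ is the Fubini–Study form in the class of $\mathcal O(1)$. Both are additive under Segre embeddings. We put $dd^c=\frac i\pi\partial\bar\partial$.

Powers of a family are fibre powers over its base. To *shrink* an irreducible variety is to replace it by a dense Zariski open subset.

### 2.1. Coordinates on an abelian scheme

Let $\pi:\mathcal A\to S$ be an abelian scheme over an irreducible variety. Fix the fourth power of a symmetric relatively ample line bundle. Let $\hat h(x)=|x|^2=\langle x,x\rangle$ be its fibrewise Néron–Tate height.

After shrinking, $S$ is smooth and closed in some $\mathbb A^a\subset\mathbb P^a$, and the bundle embeds $\mathcal A$ in $S\times\mathbb P^b$ with projectively normal fibres. We may also assume that $[2]$ is given by quartic forms with coefficients in $\mathcal O(S)$ and no common zero on $\mathcal A$. We regard $\mathcal A$ as a locally closed subvariety of a projective space $\mathbb P$, by the Segre embedding.

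The quartic forms and the Nullstellensatz give $|h(2x)-4h(x)|\ll1+h(\pi x)$. Tate's telescoping sum then gives the Silverman–Tate estimate [Si]
$$|h(x)-\hat h(x)|\ll 1+h(\pi x)\le 1+h(x).\tag{1}$$

Throughout, $N$ is a power of $2$. By iteration, $[N]$ is given by forms of degree $N^2$ on $\mathbb P^b$ whose coefficients are polynomials of degree $O(N^2)$ on $\mathbb A^a$. So on any irreducible subvariety of $\mathcal A$, the map $[N]$ is represented by forms of degree $O(N^2)$ on $\mathbb P$ that do not all vanish identically there.

### 2.2. Three inequalities

**(V) Vojta's inequality** (Rémond [R1, Théorèmes 1.1 and 1.2]). *In the setting of §2.1, let $\mathcal X\subset\mathcal A$ be closed and flat over $S$, with integral fibres of dimension $d\ge1$. After shrinking $S$, there is $\kappa>1$ such that, for every $s\in S$, no points $x_0,\dots,x_d\in X_s^\circ$ satisfy $|x_0|>\kappa\sqrt{1+h(s)}$ and*
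$$|x_{i+1}|\ge\kappa|x_i|,\qquad \langle x_i,x_{i+1}\rangle\ge(1-1/\kappa)\,|x_i||x_{i+1}|\qquad(0\le i<d).$$

Rémond states this for a single $X\subset A\subset\mathbb P^b$. His constant depends only on dimensions and degrees, and he has $\max\{1,h(X),h_1,c_{\rm NT}\}$ in place of $1+h(s)$. Here $h(X)$ is the height of a Chow form, $h_1$ is the height of polynomials giving addition and subtraction on $A$, and $c_{\rm NT}$ bounds the difference of the Weil and Néron–Tate heights.

To get the family form, spread out the Chow form and these polynomials from the generic fibre. Their coefficients become regular functions on $S$, so $h(X_s),h_1\ll1+h(s)$. The same bound holds for $c_{\rm NT}$ by (1).

**(S) Siu's inequality** [La, Theorem 2.2.15]. *Let $L,L'$ be nef line bundles on an irreducible projective variety of dimension $n$. If $L^n>n\,L^{n-1}L'$, then a positive multiple of $L-L'$ has a nonzero section.*

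**(Z) Zhang's inequality** [Z1, Theorem 5.2]. *Let $Z$ be an irreducible closed subvariety of dimension $n$ of a projective space, defined over a non-real number field $K\subset\mathbb C$. Let $u$ be a smooth real function with compact support in $Z^{\rm sm}(\mathbb C)$, such that $\theta+dd^cu>0$. Then, for all $y$ in a dense Zariski open subset of $Z$,*
$$[K:\mathbb Q]\,h(y)+\operatorname{av}_y(u)\ \ge\ \frac1{(n+1)\deg Z}\sum_{j=0}^n\int_{Z(\mathbb C)}u\,(\theta+dd^cu)^j\,\theta^{n-j}\ -\ 1,$$
*where $\operatorname{av}_y$ is the average over the conjugates of $y$ over $K$.*

This is the statement "essential minimum $\ge$ normalized height" for $\mathcal O(1)$, with its metric multiplied by $e^{-u}$ at the given complex place. We have dropped the unperturbed height of $Z$, which is nonnegative by the other half of Zhang's theorem. We have also enlarged the factor $[K:\mathbb Q]/2$ to $[K:\mathbb Q]$.

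## 3. The local calculation

Let $\mathfrak A\to M$ be the universal principally polarized abelian scheme of dimension $g$ with level-$3$ structure. The period matrix is a local coordinate on $M(\mathbb C)$. The relative Hilbert scheme $\mathrm{Hilb}=\mathrm{Hilb}(\mathfrak A/M)$ is a disjoint union of quasi-projective schemes. Fix a line bundle on $\mathfrak A$ as in §2.1, and use it to define $\hat h$ on all pullbacks of $\mathfrak A$.

A morphism $S\to\mathrm{Hilb}$ gives a flat family $\mathcal X\subset\mathcal A=\mathfrak A\times_MS$. Call the family *good* if $S$ is an irreducible variety and every $X_s$

- is integral of dimension $d\ge1$,
- has finite stabilizer in $A_s$, and
- *generates* $A_s$, meaning that the sum map $X_s^g\to A_s$ is surjective.

All powers $\mathcal X^k$ are then integral, by flatness. The family has *maximal variation* if $S\to\mathrm{Hilb}$ is generically finite onto its image.

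In this section and the next, the family is good and has maximal variation. Put
$$m=\max(g,\dim S),\qquad \mathcal B=\mathcal A^{2m},\qquad Y=\mathcal X^{2m},\qquad n=\dim Y.$$
Give $\mathcal B$ the product line bundle, so that $\hat h$ on $\mathcal B$ is the sum of the heights of the coordinates. Shrink $S$ so that §2.1 applies to $\mathcal B\subset\mathbb P$. Since the characteristic is zero, we can fix $s\in S$ at which $S\to\mathrm{Hilb}$ has injective differential.

Over a small ball $\Delta\subset S(\mathbb C)$ around $s$, write $A_t=\mathbb C^g/(\mathbb Z^g+\tau(t)\mathbb Z^g)$. The *Betti map* is
$$\beta\bigl(t,\ p+\tau(t)q\bigr)=(p,q)\in(\mathbb R/\mathbb Z)^{2g}\qquad(p,q\in\mathbb R^g).$$
It is a group isomorphism on each fibre, and $(\pi,\beta)$ is a real-analytic trivialization of $\mathcal A$ over $\Delta$. We also write $\beta$ for the product map on $\mathcal B$, and $D$ for the differential of a map.

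The flat map $\mathcal X\to S$ is smooth at a smooth point of $X_s$. After making $\Delta$ smaller, we can therefore parametrize an open piece of $\mathcal X$ holomorphically by
$$(t,w)\longmapsto(t,z(t,w)),\qquad z:\Delta\times W\to\mathbb C^g,$$
where $W\subset\mathbb C^d$ is a ball. Write $z(w)=z(s,w)$, and let $T_w\subset\mathbb C^g$ be the tangent space of $X_s$ at $z(w)$. Finally, put
$$E_w=\{\xi\in T_sS:\ \xi\text{ lifts to a tangent vector of }\mathcal X\text{ at }(s,z(w))\text{ killed by }D\beta\}.$$

**Lemma 3.** *The $E_w$ are complex subspaces of $T_sS$. Moreover $\bigcap_{w\in W}T_w=0$ and $\bigcap_{w\in W}E_w=0$.*

*Proof.* Let $v\in\bigcap T_w$. Small translations along $v$ carry a nonempty analytic open subset of $X_s$ into $X_s$. That subset is Zariski dense, so these translations stabilize $X_s$. The stabilizer is finite, so $v=0$.

Next, the differences $z(w')-z(w'')$ span $\mathbb C^g$. Otherwise all $T_w$ would lie in one hyperplane. The surjective sum map $X_s^g\to A_s$ would then have rank less than $g$ on a Zariski dense set, contradicting generic smoothness.

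For $\xi\in T_sS$, let a dot denote the derivative in the direction $\xi$, and write $\tau=\tau(s)$. The level sets of $\beta$ are the graphs of $t\mapsto p+\tau(t)q$. So the only lift of $\xi$ at $(s,z)$ killed by $D\beta$ is $(\xi,\dot\tau q)$, where $q=(\tau-\bar\tau)^{-1}(z-\bar z)$. The lifts tangent to $\mathcal X$ are $(\xi,\dot z(w)+v)$ with $v\in T_w$. Hence $\xi\in E_w$ if and only if
$$Q\bigl(z(w)-\overline{z(w)}\bigr)-\dot z(w)\in T_w,\qquad\text{where } Q=\dot\tau\,(\tau-\bar\tau)^{-1}.\tag{2}$$
This condition is complex linear in $\xi$.

Suppose that (2) holds for all $w$. Consider the maximal minors of the $g\times(d+1)$ matrix
$$\Bigl(\ \frac{\partial z}{\partial w}(w)\ \Bigm|\ Q\bigl(z(w)-\overline{z(w')}\bigr)-\dot z(w)\ \Bigr).$$
They are holomorphic in $w$, antiholomorphic in $w'$, and zero for $w'=w$. All their Taylor coefficients at a point of the diagonal therefore vanish, so they are identically zero. Thus
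$$Q\bigl(z(w)-\overline{z(w')}\bigr)-\dot z(w)\in T_w\qquad\text{for all }w,w'\in W.$$
Subtracting these relations for $w'$ and $w''$ gives
$$Q\,\overline{\bigl(z(w')-z(w'')\bigr)}\in\bigcap_wT_w=0.$$
The differences span $\mathbb C^g$, so $Q=0$. Hence $\dot\tau=0$, and (2) becomes $\dot z(w)\in T_w$.

Since $\dot\tau=0$, the image of $\xi$ in the tangent space of $\mathrm{Hilb}$ is a first-order deformation of $X_s$ inside the fixed variety $A_s$. It is thus an element of $\operatorname{Hom}(\mathcal I_{X_s},\mathcal O_{X_s})$. On $W$ it is the normal vector field $\dot z(w)\bmod T_w$, which is zero. As $X_s$ is integral, it is zero everywhere. By the choice of $s$, we get $\xi=0$. ∎

Define an endomorphism $\psi$ of $\mathcal B$ by
$$\psi(x_1,\dots,x_m,\ x_1',\dots,x_m')=(x_1,\dots,x_m,\ x_1'-x_m',\dots,x_{m-1}'-x_m',\ 0).$$
The connected manifold $\Omega=\Delta\times W^{2m}$ is an open subset of $Y^{\rm sm}(\mathbb C)$. Give it the Fubini–Study metric, and give the target torus of $\beta$ its standard flat metric.

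For $\phi\in\{\mathrm{id},\psi\}$, let $J_\phi$ be the product of the $2n$ singular values of the real differential of $\beta\circ\phi$ on $\Omega$. Then $J_\phi^2$ is real-analytic, and $J_\phi>0$ exactly where this differential is injective.

**Corollary 4.** *There is $y_0\in\Omega$ with $J_{\rm id}(y_0)>0$ and $J_\psi(y_0)=0$. The set where $J_\psi>0$ is dense in $\Omega$.*

*Proof.* By Lemma 3 and $m\ge\dim S$, we can choose $w_1,\dots,w_m$ with $\bigcap E_{w_i}=0$. Consider a point $(s,w_1,\dots,w_m,w_1',\dots,w_m')$ of $\Omega$. A tangent vector there is a tuple $(v_1,\dots,v_m,v_1',\dots,v_m')$ of tangent vectors of $\mathcal X$ over a common $\xi\in T_sS$.

If $D(\beta\circ\phi)$ kills this tuple, then $D\beta(v_i)=0$ for all $i$, so $\xi\in\bigcap E_{w_i}=0$. All the vectors are then tangent to the fibre, where $D\beta$ is injective. So $v_i=0$ and $v_i'\in T_{w_i'}$.

For $\phi=\mathrm{id}$ we also get $v_i'=0$, so the kernel is zero. For $\phi=\psi$ the remaining condition is $v_1'=\dots=v_m'$, so the kernel is isomorphic to $\bigcap T_{w_i'}$. Taking all $w_i'$ equal gives $y_0$. By Lemma 3 and $m\ge g$, another choice makes this intersection zero. So the real-analytic function $J_\psi^2$ is not identically zero on $\Omega$. ∎

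## 4. The height gap

**Proposition 5.** *Let $\mathcal X\to S$ be a good family of maximal variation. Let $h_S$ be the pullback of $h$ by a morphism from $S$ to a projective space. There are $k\ge1$ and $\varepsilon>0$ such that*
$$\hat h(x_1)+\dots+\hat h(x_k)\ge\varepsilon\,(1+h_S(s))$$
*for all $(x_1,\dots,x_k)$ in a dense Zariski open subset of $\mathcal X^k$, where $s$ is the image of the tuple in $S$.*

*Proof.* Take $k=2m$ and keep the notation of §3. After shrinking $S$ at the outset, we have $h_S(\pi y)\ll1+h(y)$. So it suffices to prove $\hat h(y)\gg1+h(y)$ on a dense Zariski open subset of $Y$. Implied constants are independent of $N$ and $y$ unless indicated.

For $\phi\in\{\mathrm{id},\psi\}$, let $Y_{N,\phi}\subset\mathbb P\times\mathbb P$ be the closure of the graph of $[N]\circ\phi$ on $Y$. It contains $Y$ as a dense open subset. On it, put $L=\mathcal O(1,1)$ and $H=\mathcal O(1,0)$. In the Segre embedding, its degree is $L^n$, and its height and Fubini–Study form on $Y$ are
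$$h_{N,\phi}(y)=h(y)+h([N]\phi(y)),\qquad \theta_{N,\phi}=\theta+([N]\circ\phi)^*\theta.$$

**Step 1: estimates on the graphs.** By (1) and $\hat h(\psi(y))\ll\hat h(y)$,
$$h_{N,\phi}(y)\ll N^2\hat h(y)+1+h(y).\tag{3}$$

Fix a relatively compact open neighbourhood $U$ of $y_0$ in $\Omega$. The part of $\mathcal B(\mathbb C)$ over $\pi(\overline U)$ is compact. There the Fubini–Study metric is comparable to the product metric given by $(\pi,\beta)$. The map $[N]$ preserves $\pi$ and multiplies $\beta$ by $N$. So on $U$ the Riemannian metric of $\theta_{N,\phi}$ satisfies
$$\|v\|_{N,\phi}^2\asymp\|v\|^2+N^2\,\|D(\beta\circ\phi)v\|^2.\tag{4}$$
Its volume form is therefore comparable to $\prod_{i=1}^{2n}(1+N\lambda_i)\,\theta^n$, where the $\lambda_i$ are the singular values of $D(\beta\circ\phi)$. These are bounded on $U$, so
$$N^{2n}J_\phi\,\theta^n\ll\theta_{N,\phi}^n\ll N^{2n}(J_\phi+1/N)\,\theta^n\qquad\text{on }U.\tag{5}$$
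By Corollary 4, $L^n\ge\int_U\theta_{N,\phi}^n\gg N^{2n}$.

By §2.1, $[N]\circ\phi$ is represented on $Y$ by forms $G_j$ of degree $e\ll N^2$, not all zero on $Y$. Let $\zeta_j$ be the coordinates on the second factor $\mathbb P$. The quotients $G_j/\zeta_j$ glue to a nonzero section of $\mathcal O(e,-1)=(e+1)H-L$ on $Y_{N,\phi}$. Since $L$ and $H$ are nef,
$$L^jH^{n-j}\le(e+1)\,L^{j-1}H^{n-j+1}\qquad(1\le j\le n).$$
Also $H^n$ is the degree of the closure of $Y$ in $\mathbb P$, which does not depend on $N$. Altogether,
$$L^{n-1}H\ll N^{2n-2},\qquad L^n\asymp N^{2n}.\tag{6}$$

**Step 2: $\hat h$ controls $h$.** Take $\phi=\mathrm{id}$ and $N$ large. By (6) and (S), there is an integer $\ell\gg N^2$ such that a positive multiple of $L-\ell H$ has a nonzero section. Outside its zero locus,
$$\ell\,h(y)\le h_{N,\rm id}(y)+O_N(1).$$
Fix $N$ so that $\ell$ exceeds the implied constant in (3). We obtain
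$$h(y)\ll1+\hat h(y)\qquad\text{on a dense Zariski open subset of }Y.\tag{7}$$

**Step 3: $\hat h$ is bounded away from zero.** Let $N$ vary again. All the $Y_{N,\phi}$ are defined over one non-real number field $K$.

Let $f\ge0$ be a smooth function with compact support in the part of $U$ where $J_{\rm id}>0$ and $J_\psi>0$. By (4), $\theta_{N,\phi}\gg_fN^2\theta$ on the support of $f$. So there is $\eta=\eta(f)>0$ such that, for all $N$ and both $\phi$,
$$\tfrac12\,\theta_{N,\phi}\le\theta_{N,\phi}\pm\eta N^2dd^cf\le2\,\theta_{N,\phi}.$$
Apply (Z) to $Y_{N,\rm id}$ with $u=\eta N^2f$, and to $Y_{N,\psi}$ with $u=-\eta N^2f$. Each mixed form in (Z) lies between $2^{-n}\theta_{N,\phi}^n$ and $2^n\theta_{N,\phi}^n$. Using (5) and (6), we get
$$[K:\mathbb Q]\,h_{N,\rm id}(y)+\eta N^2\operatorname{av}_y(f)\ \ge\ c_1\eta N^2\int fJ_{\rm id}\,\theta^n-1,$$
$$[K:\mathbb Q]\,h_{N,\psi}(y)-\eta N^2\operatorname{av}_y(f)\ \ge\ -c_2\eta N^2\int f\,(J_\psi+1/N)\,\theta^n-1.$$
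These hold on a dense Zariski open subset of $Y$ that depends on $f$ and $N$. The constants $c_1,c_2>0$ come only from $n$, (5) and (6), so they depend on neither $f$ nor $N$.

By Corollary 4, the open subset of $U$ where $c_1J_{\rm id}>c_2J_\psi>0$ is nonempty, since it has points arbitrarily close to $y_0$. Fix a nonzero $f$ supported there and add the two inequalities. The averages cancel. For all large $N$ we obtain, using (3) and (7),
$$N^2\ll h_{N,\rm id}(y)+h_{N,\psi}(y)\ll N^2\hat h(y)+1$$
on a dense Zariski open subset that depends on $N$. Fixing one large $N$ gives $\hat h(y)\gg1$ there. With (7), this gives $\hat h(y)\gg1+h(y)$. ∎

## 5. Proof of Theorem 1

Suppose that the fibres $X_s$ have dimension at most $d$. We use induction on $d$ and, for fixed $d$, on $\dim S$, starting from the empty base. If $d=0$, the fibres have bounded cardinality. Let $d\ge1$.

**Step 1: reduction to a good family.** We may assume that $S$ is irreducible. We may also replace $S$ by any irreducible variety that is dominant and generically finite over it. Indeed, the image contains a dense open set, and induction covers the complement. So we can make the following reductions on the geometric generic fibre $X\subset A$ and spread them out.

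- *$X$ is irreducible of dimension $d$.* We have $X^\circ\cap X'\subset X'^\circ$ for every closed $X'\subset X$, so components can be treated separately. Induction covers those of smaller dimension.
- *$X$ contains $0$.* Translate by a section, and adjoin its value to $\Gamma$. The rank grows by at most one, which at worst replaces $c$ by $c^2$.
- *$X$ generates $A$.* The chain $X\subset X+X\subset\cdots$ grows strictly in dimension until it stabilizes at an abelian subvariety. Replace $A$ by this subvariety, and intersect $\Gamma$ with it.
- *$A$ is principally polarized with level-$3$ structure.* Choose an isogeny onto $A$ from such an abelian variety. Replace $\Gamma$ by its preimage, which has the same rank. Replace $X$ by a component $X'$ of its preimage. Then $X'$ generates and maps onto $X$, and its points above $X^\circ$ lie in $X'^\circ$.
- *$X$ has finite stabilizer.* Otherwise, after shrinking $S$, every $X_s^\circ$ is empty.

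After shrinking $S$, the family is flat and good, and §2.1 and (V) apply to it.

**Step 2: separation of points.** Consider the family with base $\mathcal X$ whose fibre at $x\in X_s$ is $X_s-x\subset A_s$. It is good. Let $\Phi:\mathcal X\to\mathrm{Hilb}$ be its classifying map. Stabilizers are finite, so each $\Phi(X_s)$ is a complete variety of dimension $d$.

Suppose first that $\Phi$ is not generically finite, so that its image has dimension less than $\dim S+d$. Embed the relevant component of $\mathrm{Hilb}$ in a projective space. A general linear subspace of codimension $d$ cuts the closure of $\Phi(\mathcal X)$ in $\mathrm{Hilb}$ in a variety $S'$ with $\dim S'<\dim S$. This subspace meets every $\Phi(X_s)$. So every $X_s$ is a translate of a fibre of the universal family over $S'$, and we are done by induction on the dimension of the base.

We may therefore assume that the family over $\mathcal X$ has maximal variation, and apply Proposition 5 to it. Its $k$-th power is isomorphic to $\mathcal X^{k+1}$, with $(x_0,\dots,x_k)$ corresponding to the tuple $(x_1-x_0,\dots,x_k-x_0)$ over the base point $x_0$. For $x\in X_s$, put
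$$R=\sqrt{1+h(s)},\qquad\nu(x)=\max\{R,|x|\}.$$
By (1), $\nu(x)^2\ll1+h(x)$. Hence there are $\delta>0$ and a closed $Z\subsetneq\mathcal X^{k+1}$ such that
$$\max_i|x_i-x_0|>\delta\,\nu(x_0)\qquad\text{for all }(x_0,\dots,x_k)\in\mathcal X^{k+1}\setminus Z.\tag{8}$$
Shrink $S$ so that $Z$ contains no fibre $X_s^{k+1}$.

**Step 3: clusters are small.** Call $\Sigma\subset X_s^\circ\cap\Gamma$ a *cluster* if $|x'-x|\le\delta\,\nu(x)$ for all $x,x'\in\Sigma$. By (8), a cluster satisfies $\Sigma^{k+1}\subset Z$. The following claim therefore bounds the size of every cluster by $c_0^{1+r}$, with $c_0$ independent of $s$ and $\Gamma$.

*Claim. Let $j\ge1$, and let $Z\subset\mathcal X^j$ be any closed subset that contains no fibre $X_s^j$. There is $c_0$ such that, for all $s$ and $\Gamma$, every $\Sigma\subset X_s^\circ\cap\Gamma$ with $\Sigma^j\subset Z$ has at most $c_0^{1+r}$ elements.*

For $j=1$, the fibres of $Z$ have dimension less than $d$, so the induction on $d$ applies. For $j>1$, let $Z'\subset\mathcal X^{j-1}$ be the set of points whose whole fibre under the projection $\mathcal X^j\to\mathcal X^{j-1}$ lies in $Z$. The projection is flat, hence open, so $Z'$ is closed. It contains no $X_s^{j-1}$.

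If $\Sigma^{j-1}\subset Z'$, use induction on $j$. Otherwise $\Sigma$ lies in the fibre of $Z$ over a point of $\mathcal X^{j-1}\setminus Z'$. These fibres form one algebraic family and have dimension less than $d$, so the induction on $d$ applies again. This proves the claim.

**Step 4: covering by clusters.** We work in the $r$-dimensional Euclidean space $\Gamma\otimes\mathbb R$. A ball of radius $t$ is covered by at most $(1+2t/t')^r$ balls of radius $t'$: take a maximal $t'$-separated subset and compare volumes. Taking $t=1$ and $t'=1/\sqrt{2\kappa}$, we cover the space by at most $(1+\sqrt{8\kappa})^r$ cones, in each of which
$$\langle x,x'\rangle\ge(1-1/\kappa)\,|x||x'|.$$

In one cone, consider the points of $X_s^\circ\cap\Gamma$ with $|x|>\kappa R$. If there are any, let $t$ be the infimum of their norms. Select one of norm at most $2t$, and discard all those of norm at most $2\kappa t$. Repeat with the remaining points. Each selected point has norm at least $\kappa$ times that of the previous one. By (V), no points remain after $d$ rounds.

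The points with $|x|\le\kappa R$ satisfy $R\le\nu(x)\le\kappa R$. So $X_s^\circ\cap\Gamma$ is covered by at most $1+d(1+\sqrt{8\kappa})^r$ sets of the form
$$\{x\in X_s^\circ\cap\Gamma:\ t\le\nu(x)\le2\kappa t\},\qquad t>0.$$
Each such set is covered by at most $(1+8\kappa/\delta)^r$ balls of radius $\delta t/2$, and its points in any one of these balls form a cluster. Therefore
$$\#(X_s^\circ\cap\Gamma)\le\bigl(1+d(1+\sqrt{8\kappa})^r\bigr)\,(1+8\kappa/\delta)^r\,c_0^{1+r}\le c^{1+r},$$
with $c$ independent of $s$ and $\Gamma$. ∎

## 6. Proof of Theorem 2

Choose a smooth projective family of genus-$g$ curves with a section $o$, over a variety $S$, in which every genus-$g$ curve over $\overline{\mathbb Q}$ occurs. For example, let $S$ be the universal curve over the moduli space of curves with level-$3$ structure. Let $\mathcal A$ be the relative Jacobian, and let $\mathcal X$ be the image of $(P,P')\mapsto[P+P'-2o]$. Theorem 1 gives a constant $c\ge1$ that depends only on $g$.

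Let $s$ correspond to $C$. Since $C$ is not hyperelliptic, its symmetric square $C^{(2)}$ maps isomorphically onto the surface $X_s$. Harris and Silverman [HS, Theorem 2] show that the symmetric square of a non-hyperelliptic, non-bielliptic curve contains no elliptic curve. Also, $X_s$ is not a translate of an abelian surface, because it generates $\operatorname{Jac}(C)$ and $g\ge3$. Hence $X_s^\circ=X_s$.

For a point $P$ of degree at most $2$ over $F$, put $D_P=P+P'$. Here $P'$ is the conjugate of $P$, or $P$ itself if $P$ is rational. If there are no such points, there is nothing to prove. Otherwise fix one, $P_0$, and put
$$\Gamma=\operatorname{Jac}(C)(F)+\mathbb Z\,[D_{P_0}-2o].$$
This group has rank at most $\rho+1$. The divisor $D_P-D_{P_0}$ is defined over $F$, so $[D_P-2o]\in X_s\cap\Gamma$. The map $P\mapsto[D_P-2o]$ is at most two-to-one. The number of points $P$ is therefore at most
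$$2c^{2+\rho}\le(2c^2)^{1+\rho}.\qquad∎$$
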